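\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\begin{document}

\begin{center}
{\Large\bf On the Number of Cycle Lengths in Regular Hamiltonian Graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
{\bf Abstract}

\medskip

\parbox{4.4in}{\small
Jacobson and Lehel conjectured that, for $k\ge3$, a $k$-regular Hamiltonian graph of order $n$ has cycles of linearly many lengths. They also found such graphs with only $\frac{k-2}{2k}n+k$ cycle lengths. We prove the conjecture, and show that their examples are asymptotically extremal for every fixed $k\ge3$. In particular, a cubic Hamiltonian graph has at least $n/6-o(n)$ cycle lengths, and the constant $1/6$ is best possible.}
\end{center}

\bigskip

Bondy~\cite{Bo} proved that a Hamiltonian graph of order $n$ and size at least $n^2/4$ has cycles of all lengths from $3$ to $n$, unless it is $K_{n/2,n/2}$. For sparse graphs, Bondy and Vince~\cite{BV} showed that minimum degree three forces two cycles whose lengths differ by one or two. Verstra\"ete~\cite{V1} showed that average degree $8k$ forces cycles of $k$ consecutive even lengths, and Liu and Montgomery~\cite{LM} later obtained strong control of the position of such an interval. A degree condition alone, however, cannot make the number of cycle lengths grow with $n$.

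\medskip

In 1999, Jacobson and Lehel (see~\cite{BGS,MPRRW}) asked how few cycle lengths a $k$-regular Hamiltonian graph of order $n$ can have, and conjectured that the answer is linear in $n$ for $k\ge3$. Milans, Pfender, Rautenbach, Regen and West~\cite{MPRRW} proved that a cycle with $m$ chords contains cycles of $(1-o(1))\sqrt m$ lengths. The best earlier bound that we know of is $n^{1-o(1)}$, due to Buci\'c, Gishboliner and Sudakov~\cite{BGS}, and it holds for all Hamiltonian graphs of minimum degree at least three. We prove the conjecture and determine the constant.

\begin{theorem}\label{main}
Let $k\ge3$. Every $k$-regular Hamiltonian graph of order $n$ has cycles of at least
\[
\frac{k-2}{2k}\,n-O_k\!\left(\frac{n}{\sqrt{\log n}}\right)
\]
different lengths.
\end{theorem}

The example of Jacobson and Lehel shows that this is sharp up to the error term. Take $n/2k$ copies of $K_{k,k}$, remove an edge from each, and join the copies in a ring so as to restore regularity. The cycle lengths are the even numbers in $[4,2k]\cup[2n/k,n]$, and for large $n$ there are $\frac{k-2}{2k}n+k$ of them.

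\medskip

Our plan is to reserve a short arc of the cycle which can be replaced by paths whose lengths form an arithmetic progression with $n^{0.51}$ terms. The rest of the cycle is then shortened in steps small enough for the progression to fill the gaps. Where no progression can be found, the chords are so well organised that they can be counted directly. Joining pieces of adjustable length in series is the method of~\cite{BGS} and~\cite{LM}, and rerouting a Hamilton cycle through nearby pairs of chords is also a familiar device (see~\cite{GKN}). We use two classical results. The Erd\H{o}s--Szekeres theorem~\cite{ES} states that $r$ distinct numbers in any order contain a monotone subsequence of length at least $\sqrt r$. The Marcus--Tardos theorem~\cite{MT} states that an $N\times N$ zero-one matrix avoiding a fixed permutation pattern has $O(N)$ ones.

\medskip

Throughout, $G$ is a $k$-regular Hamiltonian graph of large order $n$. Implied constants depend only on $k$, logarithms are binary, and $\eta=(\log n)^{-1/2}$. We omit rounding where it is harmless. The length of a path or cycle $P$ is written $|P|$, and $m(C)$ is the number of chords in $G$ of a cycle $C$.

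A {\em route} for a path $P$ is a path with the same ends. An {\em $r$-progression} is an arithmetic progression with difference two and at least $r$ terms. A set of integers has {\em weight} $\lambda\ge1$ if it contains $a,b,c,d$, not necessarily distinct, with
\[
a-b+c-d=2\lambda .
\]
A set may have several weights. If it has two elements differing by one or two, then it has weight one. A {\em gadget} on a path or cycle $C$ is a graph containing a subpath $P$ of $C$, its {\em base}, and no other vertex of $C$. Its {\em lengths} are the lengths of the routes for $P$ that it contains, and its weights are the weights of this set. In vertex-disjoint gadgets, routes may be chosen independently.

The basic example is a {\em tripod}: a subdivided $K_{1,3}$ meeting a path $P$ exactly in its leaves $x,y,z$, which occur in this order. Add the lengths of the routes that use the tripod from $x$ to $y$ and from $y$ to $z$. Subtract $|P|$ and the length of the route that uses it from $x$ to $z$. What remains is twice the length of the leg ending at $y$. So the tripod and the subpath from $x$ to $z$ form a gadget whose weight is the length of the middle leg. The Erd\H{o}s--Szekeres theorem now gives the following.

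\begin{quote}
$(*)$ If a path $Q$, disjoint from $P$, is joined to $P$ by $r$ disjoint paths, then there are $\lfloor\sqrt r/3\rfloor$ disjoint gadgets on $P$, the weight of each being the length of one of the joining paths. Five disjoint edges between $P$ and $Q$, and hence any $10k$ edges of $G$ between them, give a gadget of weight one.
\end{quote}

Our first lemma turns weights into differences.

\begin{lemma}\label{collide}
Let $s=\lceil2\log n\rceil$. For $i\le s$, let $A_i$ be a set of integers of diameter at most $n$ and weight $\lambda_i$. Then $A_1+\dots+A_s$ has two elements differing by $2\lambda_i$, for some $i$.
\end{lemma}

\begin{proof}
Write $a_i-b_i+c_i-d_i=2\lambda_i$. The $2^s$ subset sums of the numbers $a_i-b_i$ take at most $2sn+1<2^s$ values. So there are disjoint sets $I\ne\emptyset$ and $J$ with the same sum. Fix $p\in I$. For one element of the sumset, take $c_p$, take $b_i$ for $i\in I\setminus\{p\}$, and take $a_j$ for $j\in J$. For the other, take $d_p$, $a_i$ and $b_j$ instead. Make the same choices at the remaining indices. The difference is $(c_p-d_p)+(a_p-b_p)=2\lambda_p$.
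\end{proof}

In particular, the sum of $u$ such sets of weight one contains a $u/(3\log n)$-progression. Together with $(*)$, this gives progressions whose size is almost the square root of the number of edges between two paths. We need to pass the square root.

\begin{lemma}\label{two}
Let $n^{0.05}\le\sigma\le n$. Let $P$ and $Q$ be disjoint paths of length at most $\sigma$, joined by a matching of size $\sigma^{0.999}$. Then the lengths of the routes for $P$ in this graph contain a $\sigma^{0.52}$-progression.
\end{lemma}

\begin{proof}
Cut $P$ and $Q$ at the median ends of the matching. This gives two submatchings of size at least $\sigma^{0.998}$ that use disjoint subpaths of $P$ and disjoint subpaths of $Q$. By $(*)$ and Lemma~\ref{collide}, the first supplies a $\sigma^{0.49}$-progression. Adding $\{0,2\lambda\}$ to an $r$-progression with $r\ge\lambda$ produces an $(r+\lambda)$-progression. By Lemma~\ref{collide}, it is therefore enough to use the second submatching to find disjoint gadgets of weight at most $\sigma^{0.49}$ on some route: either $\sigma^{0.53}$ of them, or $\sigma^{0.2}$ of them each of weight at least $\sigma^{0.4}$.

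Take every $\lceil\sigma^{0.4}\rceil$-th edge of the second submatching along $Q$, and divide these edges into consecutive groups of $q=3\cdot4^{60}$. A group, with the subpath of $Q$ that it spans, is a {\em comb}, and its ends on $P$ are its {\em feet}. There are at least $\sigma^{0.597}$ disjoint combs, and at most $\sigma^{0.59}$ of them span more than $\sigma^{0.41}$ edges of $Q$. Keep $M=\sigma^{0.59}$ of the others. Within a comb, any two feet are joined by a path of length between $\sigma^{0.4}$ and $2\sigma^{0.41}$.

Put $r=\lceil\sigma^{0.01}\rceil$ and list all the feet in order along $P$. For $5\le j\le60$, divide the list into consecutive {\em $j$-runs} of $r^j$ feet, the last possibly shorter. There is just one $60$-run. For each comb, take the least $j\ge5$ such that some $j$-run contains $3\cdot4^j$ of its feet, and assign the comb to such a run. At least $M/60$ combs have the same value of $j$.

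If $j=5$, these combs are assigned to at least $M/(60r^5)\ge\sigma^{0.53}$ different runs. A tripod from one comb in each run gives the required gadgets.

If $j>5$, each of these combs has feet in four different $(j-1)$-runs $I_1<I_2<I_3<I_4$ inside its $j$-run. The $j$-runs receiving fewer than $r^5$ combs account for at most $r^5(qM/r^6+1)=o(M)$ of them. In a run receiving $M'\ge r^5$ combs, at least $M'/r^4$ have the same quadruple. Use one of these to reroute $P$ from $I_1$ to $I_3$. The subpath containing $I_2$ is now off the route, and the remaining combs join it to the subpath containing $I_4$. By $(*)$ we obtain at least $\sqrt{M'}/(4r^2)$ disjoint gadgets, with weights between $\sigma^{0.4}$ and $2\sigma^{0.41}$. Summing over the runs gives at least $\sqrt M/(40r^2)\ge\sigma^{0.2}$ gadgets.
\end{proof}

An {\em ear} of a path or cycle is either a chord, or a path of length two meeting it exactly in its ends. Two ears {\em cross} if their four ends are distinct and alternate. The {\em span} of an ear of a path is the subpath between its ends, and its {\em width} is the length of the span. On a cycle we use the shorter arc. If a path has $s$ pairwise non-crossing chords, then using them as shortcuts in order of increasing width gives $s+1$ routes of different lengths.

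\begin{lemma}\label{greedy}
Let $P$ be a path with $m$ chords, at most $k-2$ at each vertex. Then either $P$ with its chords is a gadget of weight one, or at least $m/(k-1)$ of the chords are pairwise non-crossing.
\end{lemma}

\begin{proof}
Order the vertices along $P$. Suppose that $xy$, $z_1t_1$ and $z_2t_2$ are chords with $z_1<z_2<x$ and $x<t_1,t_2<y$. On the route that uses $xy$ there is a tripod with centre $t_2$. One leg is the chord $t_2z_2$. Another follows $P$ to $t_1$ and then goes to $z_1$. The third follows $P$ to $y$ if $t_1\le t_2$, and to $x$ otherwise. The middle leg is $t_2z_2$, so we have weight one.

Assume that $P$ with its chords does not have weight one. Choose the chord $xy$, where $x<y$, with $x$ largest and then $y$ smallest. A chord with an end strictly between $x$ and $y$ has its other end before $x$. By the first paragraph, all these chords have the same left end, so there are at most $k-2$ of them. Discard them, shorten the path using $xy$, and repeat. Each step uses up at most $k-1$ chords, and the chosen chords do not cross.
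\end{proof}

We shall often partition the vertices of a path or cycle into subpaths, called {\em blocks}. Given a family of ears, the {\em cell} of two blocks $X,Y$ consists of those with one end in $X$ and the other in $Y$. The cell is {\em proper} if $X\ne Y$. To {\em switch} on two disjoint ears of a proper cell, add the ears, and delete the edges and interior vertices of the subpaths of $X$ and $Y$ between their ends. Two sets of ears {\em clash} if every ear of one crosses every ear of the other.

\begin{lemma}\label{switch}
Let $C$ be a cycle partitioned into blocks.
\begin{enumerate}
\item[\rm(a)] Let $f,f'$ be disjoint ears in a proper cell. If they cross, then switching on them gives a cycle. If they do not, let $h,h'$ lie in another proper cell, where the four ears are disjoint and $\{h,h'\}$ clashes with $\{f,f'\}$. Then switching on both pairs gives a cycle.
\item[\rm(b)] Suppose that no two different proper cells contain clashing sets of $t$ ears each. Then we can discard at most $4t$ ears from each proper cell so that no two remaining ears in different proper cells cross.
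\end{enumerate}
\end{lemma}

\begin{proof}
Consider two different proper cells. If they share no block, then either they clash or no ear of one crosses an ear of the other. If they share a block, then whether two ears cross depends only on the order of their ends in that block. In particular, the ends of clashing sets occupy disjoint subpaths of a shared block.

In (a), deleting the two subpaths leaves two arcs of $C$. If $f,f'$ cross, they join these arcs into one cycle. Otherwise they close each arc into a cycle. The two subpaths deleted by $h,h'$ then lie one on each cycle, and the second switch merges the cycles.

For (b), discard from each proper cell its first $t$ and last $t$ ears in each of its two blocks. If surviving ears of different cells cross, then the first paragraph gives clashing sets of size $t$ among the discarded ears.
\end{proof}

Lemma~\ref{switch} applies to a path by adding an edge between its ends; switching then produces a route. The next lemma measures what a non-crossing family is worth when the small gaps can be filled.

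\begin{lemma}\label{sweep}
Let $\log n\le L\le n/\log n$ and $D\ge L\log n$. Let $P$ be a path of order at most $n$, partitioned into $O(n/L)$ blocks of order at most $L$. Let $\mathcal E$ be a set of non-crossing, internally disjoint ears of width at least two, lying in different proper cells. Suppose that at most $n/(L\log n)$ of them have pairwise edge-disjoint spans. Let $a$ be the total order of the blocks containing an end of one of these ears, and let $S$ be the set of lengths of routes for $P$ in $P\cup\bigcup\mathcal E$.

Let $A$ be a set of integers with $\min A=0$ and $\max A\ge D$, whose consecutive elements differ by at most $g$. Then $S+A$ contains at least $a/g-O(n/\log n)$ integers less than $|P|$.
\end{lemma}

\begin{proof}
The cells of $\mathcal E$ form an outerplanar graph on the blocks, so $|\mathcal E|=O(n/L)$. The spans form a forest under inclusion, with at most $n/(L\log n)$ leaves. The {\em face} of an ear consists of the edges of its span lying in no smaller span. The {\em outer face} consists of the edges lying in no span. An ear {\em borders} its own face and the face of its parent, which is the outer face if it has no parent.

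Take the ears in order of increasing width, each time replacing the part of the current route between the ends of the ear by the ear itself. At each step the length decreases by a non-negative amount, which is at least the size of the face minus two. Call a face {\em large} if this decrease exceeds $D$, or if it is the outer face. There are at most $n/D+1$ large faces. By the bound on the leaves, only $O(n/(L\log n))$ ears border a large face.

If a block contains both an end of an ear and an edge of a large face, then it contains an end of an ear bordering that face. So such blocks have total order $O(n/\log n)$. It follows that the decreases of size at most $D$ sum to at least $a-O(n/\log n)$. For such a decrease, from $\ell$ to $\ell'$, the set $\ell'+A$ has at least $(\ell-\ell')/g$ elements in $[\ell',\ell)$. These intervals are disjoint.
\end{proof}

The constant in Theorem~\ref{main} comes from the following lemma.

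\begin{lemma}\label{coarse}
Let $P$ be a path of order at most $n$ with $m$ chords, at most $k-2$ at each vertex. Let $S$ be the set of lengths of routes for $P$ in this graph, and let $A$ be an $n^{0.51}$-progression. Then $|S+A|\ge m/k-O(n/\log n)$.
\end{lemma}

\begin{proof}
Assume that $\min A=0$, and put $D=n^{0.51}$ and $L=n^{0.501}$. Start with $P$. As long as some route is shorter than the current one by between $1$ and $D$, move to it. Let $P^*$ be the final route. The number of vertices off $P^*$ is $y=|P|-|P^*|$. The set $S+A$ does not omit two consecutive integers of $[\,|P^*|,|P|)$.

Every ear of $P^*$ either has width greater than $D$, in which case we call it {\em long}, or has length two and width at most two. Partition $P^*$ into blocks of order $L$, the last possibly smaller, and consider the $O(n^{0.998})$ cells of long ears. Suppose that two cells contain clashing sets of $t$ ears, where $t$ is a large constant. As degrees are bounded, we can choose four disjoint ears $f,f',h,h'$ as in Lemma~\ref{switch}(a), with the ends of $f,f'$ at distance at least ten in one block. Switching shortens $P^*$ by between $1$ and $4L$, which is impossible.

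So we may apply Lemma~\ref{switch}(b). Afterwards, discard all cells left with fewer than $k^2$ ears. In total, $O(n^{0.998})$ ears have been discarded. A vertex is the middle of fewer than $k^2$ ears, so by Hall's theorem we can choose internally disjoint ears, one from each surviving cell. Call the blocks of these cells {\em active}, and let $a$ be their total order. By Lemma~\ref{sweep}, $S+A$ contains at least $a/2-O(n/\log n)$ integers less than $|P^*|$.

Let $Z$ be the set of vertices in inactive blocks that are not ends of discarded ears. No long ear ends in $Z$. Hence every edge at $Z$ that is not in $P^*$ leads to a vertex $w$ off $P^*$, and any two neighbours of $w$ in $Z$ are within distance two on $P^*$. So $w$ has at most three neighbours in $Z$, and if it has three they are consecutive. Let $W$ be the number of vertices $w$ with three. A vertex of $Z$ has as many edges outside $P^*$ as it has chords of $P$. Counting the ends of the chords of $P$ therefore gives
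\[
2m\le(2y+W)+(k-2)(y+a)+O(n^{0.998})\le k(y+a)+W+O(n^{0.998}).
\]

Each of the $W$ vertices can be inserted between its first two neighbours, and an edge of $P^*$ is chosen by at most $k$ of them. So $u=\lceil W/k\rceil$ insertions can be made independently. Thus $S$ contains all of $[\,|P^*|,|P^*|+u]$, and $S+A$ has at least $(y+u)/2-1$ elements in $[\,|P^*|,|P|)$. Altogether,
\[
|S+A|\ge\frac{y+a}{2}+\frac{W}{2k}-O\!\left(\frac n{\log n}\right)\ge\frac mk-O\!\left(\frac n{\log n}\right). \qedhere
\]
\end{proof}

Call a cycle $C$ of $G$ {\em rich} if $G$ has at least $m(C)/k-O(\eta n)$ cycle lengths not exceeding $|C|$. A Hamilton cycle has $m_0=(k-2)n/2$ chords, so Theorem~\ref{main} says that it is rich. Cycles of length at most $\eta n$ are trivially rich, and we disregard them.

\begin{corollary}\label{rich}
Suppose that $G$ contains $u$ disjoint gadgets on a cycle $C$, with bases of length at most $n/\log n$ and with $O(\eta n)$ vertices off $C$ in total. Then $C$ is rich in each of the following cases:
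\begin{enumerate}
\item[\rm(a)] $u\ge n^{0.6}$ and the gadgets have weight one;
\item[\rm(b)] the lengths of each gadget contain an $r$-progression, where $r\ge2$ and $ur\ge n^{0.515}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Some arc of length $O(n/\log n)$ contains at least $u/\log n$ of the bases. The lengths of its routes contain an $n^{0.51}$-progression, by Lemma~\ref{collide} in case (a). Apply Lemma~\ref{coarse} to the complementary arc. The resulting cycles have length at most $|C|+O(\eta n)$, so only $O(\eta n)$ of their lengths exceed $|C|$.
\end{proof}

We next show that if a cycle is not rich, then its chords come in large bundles. From now on,
\[
R=\lceil n^{1/10^5}\rceil\qquad\text{and}\qquad L=R^{10^4}=(1+o(1))n^{0.1}.
\]

\begin{lemma}\label{bundles}
Partition a cycle $C$ of $G$ into blocks of order $L$, the last possibly smaller. Then either $C$ is rich, or all but $O(n/\log n)$ of its chords lie in cells with at least $L/R^3$ chords.
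\end{lemma}

\begin{proof}
Let $J=10^5-1$. For $10^4\le j\le J$, take nested partitions of $C$ into {\em $j$-blocks} of order $\sigma_j=R^j$, the last possibly smaller. A $j$-cell is {\em dense} if it has at least
\[
\theta_j=\sigma_jR^{-2}(\log n)^{-3(J-j)}
\]
chords. There are at most $R^2$ cells at level $J$, so only $O(n/R)$ chords lie outside the dense $J$-cells. If the second alternative fails, then for some $j<J$ at least $n/\log n$ chords lie in a dense $(j+1)$-cell but not in a dense $j$-cell. Call a dense $(j+1)$-cell {\em spread} if a proportion at least $1/(k\log n)$ of its chords are of this kind. The spread cells contain at least $n/(2\log n)$ chords.

A spread cell has at least $\theta_jR(\log n)^2/k$ chords in $j$-cells that are not dense. Its $j$-cells with fewer than $\theta_j/R$ chords contain at most $\theta_jR$ chords in all. So it has at least $R(\log n)^2/(2k)$ $j$-cells with at least $\theta_j/R\ge\sigma_j/R^4$ chords each. Call these {\em heavy}. Each proper heavy cell contains a matching of size $\sigma_j^{0.999}$.

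Inside the blocks of the spread cell, there are disjoint arcs $X,Y$, made up of $N$ $j$-blocks in total, with $\Omega(N\log n)$ heavy cells between them. This is clear if the spread cell is proper. If it is not, bisect its block repeatedly, and use the fact that there are at most $\log n$ depths. By the Marcus--Tardos theorem, there are $j$-blocks $X_1,\dots,X_5$ in order along $X$, and $Y_1,\dots,Y_5$ in order along $Y$, such that the cells
\[
X_1Y_1,\quad X_2Y_3,\quad X_3Y_5,\quad X_4Y_2,\quad X_5Y_4
\]
are heavy. Pick a chord from each. On any cycle having $X$ and $Y$ as subpaths, either the first and fifth chords cross, or the second and fourth do. Switching on the crossing pair gives a cycle that contains $Y_5$ and avoids $X_3$. By Lemma~\ref{two}, this cycle has a gadget with base $Y_5$ whose lengths contain a $\sigma_j^{0.52}$-progression.

A maximal family of spread cells with pairwise disjoint blocks has at least $n/(4k\sigma_{j+1}\log n)$ members. Carry out the above switch in $u=\lceil n/(R\sigma_{j+1})\rceil$ of them, one after another. We lose $O(n/R)$ vertices and chords, and obtain $u$ disjoint gadgets. Since $u\sigma_j^{0.52}\ge nR^{-2}\sigma_j^{-0.48}\ge n^{0.515}$, Corollary~\ref{rich}(b) shows that the new cycle is rich. Hence so is $C$.
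\end{proof}

Bundles that cross one another can be removed, and their removal pays for itself in cycle lengths.

\begin{lemma}\label{untangle}
$G$ has a cycle $C$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $G$ has at least $(m_0-m(C))/(k-1)-O(\eta n)$ cycle lengths greater than $|C|$.
\item[\rm(ii)] There are $O(\eta n)$ edges between $V(C)$ and the rest of $G$.
\item[\rm(iii)] Either $C$ is rich, or we can discard $O(\eta n)$ chords so that any two remaining chords that cross and have width at least $L$ can be written as $xy$ and $x'y'$, with $x'$ within distance $L$ of $x$ and $y'$ within distance $L$ of $y$ on $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We maintain a cycle $C$, initially a Hamilton cycle, and a family of disjoint gadgets on $C$, each of weight one and order $O(L)$. We stop if $C$ is rich. By Corollary~\ref{rich}(a), this happens at the latest when there are $n^{0.6}$ gadgets.

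Otherwise, partition $C$ afresh into blocks of order $L$. Call a chord {\em poor} if its cell has fewer than $L/R^3$ chords, or if it has an end in a block meeting a gadget. By Lemma~\ref{bundles}, there are $O(n/\log n)$ poor chords. Call a vertex {\em crowded} if it lies in an arc in which more than a proportion $\eta$ of the vertices are ends of poor chords. A minimal cover of the crowded vertices by such arcs covers no vertex three times, so $O(\eta n)$ vertices are crowded.

Consider the chords in proper cells that are not poor and have no crowded end. They occupy $O(nR^3/L)$ cells. Put $t=L^{0.9}$. If no two of these cells contain clashing sets of $t$ such chords, then Lemma~\ref{switch}(b) gives the second alternative of (iii), and we stop.

So let $F$ and $F'$ be such clashing sets, with $F$ in the cell of $X$ and $Y$. Put $K=\lceil\log n\rceil$. Greedily choose $K^2$ disjoint chords of $F$ whose ends in $X$ are pairwise at distance at least $L^{0.8}$. Among them are $f_1,\dots,f_K$ whose ends occur in monotone order along both $X$ and $Y$. Let $w_i$ be the sum of the distances between the ends of $f_i$ and $f_{i+1}$ along $X$ and along $Y$, and choose $i$ to minimise $w_i$. Reversing the sequence if necessary, assume that $i\ge K/2$. Let $Q$ be the path that follows $X$ from $f_1$ to $f_i$, traverses $f_i$, and follows $Y$ back to $f_1$. Then $|Q|\ge L^{0.8}$ and $w_i=O(|Q|/K)$.

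By the pigeonhole principle, $F'$ contains disjoint chords $h,h'$ whose ends are within distance $L^{0.6}$ in both blocks. Switch on $f_i,f_{i+1}$, and also on $h,h'$ if $f_i$ and $f_{i+1}$ do not cross. By Lemma~\ref{switch}(a), the result is a cycle $C^\circ$. It contains $Q$ and has lost $O(|Q|/K)$ vertices. Let $C'$ be obtained from $C^\circ$ by replacing $Q$ with $f_1$. The existing gadgets are gadgets on both cycles. Let $m_Q$ be the number of chords of $C^\circ$ with both ends in $Q$. We use the first of the following cases that applies.

\smallskip

{\em Case 1: $Q$ with these $m_Q$ chords has weight one.} Add this gadget to the family, and continue with $C^\circ$.

\smallskip

{\em Case 2: more than $L^{0.5}$ chords of $C$ that are not poor join the interior of $Q$ to $C'$.} These chords end in $O(R^3)$ blocks, none of which meets a gadget. Each block meets $C'$ in at most three subpaths. So $10k$ of the chords join the interior of $Q$ to one such subpath. By $(*)$, there is a new gadget of weight one and order $O(L)$ on $C'$. Add it to the family, and continue with $C'$.

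\smallskip

{\em Case 3: neither of the above holds.} By Lemma~\ref{greedy}, $G$ has at least $m_Q/(k-1)$ cycle lengths in $(|C'|,|C|\,]$. The ends of $f_1$ are not crowded, so $O(\eta|Q|)$ poor chords meet $Q$. Hence $O(\eta|Q|)$ edges join $V(C)\setminus V(C')$ to $V(C')$, and $m(C)-m(C')\le m_Q+O(\eta|Q|)$. Continue with $C'$.

\smallskip

Each step adds a gadget or shortens the cycle, so the process stops. Cases 1 and 2 occur at most $n^{0.6}$ times, and each occurrence removes $O(L)$ vertices and chords. The lengths $|Q|$ in Case 3 sum to $O(n)$, and the intervals of cycle lengths found in that case are disjoint. This proves (i) and (ii).
\end{proof}

Our last lemma is a local one.

\begin{lemma}\label{local}
Let $X$ and $Y$ be disjoint arcs of a cycle of $G$, and consider any set of chords of the cycle. Let $xy$ be one of them with both ends in $X$, and let $T=t_1\dots t_j$ be the interior of its span in $X$, where $j>2k/(k-2)$. Suppose that each $t_i$ has $k-2$ chords, each leading to $Y$ or to a vertex of $X$ outside this span. Then either $X$ with its chords is a gadget of weight one, or $Y\cup T$ with the chords between $Y$ and $T$ is a gadget of weight one on $Y$.
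\end{lemma}

\begin{proof}
Suppose that neither holds. By the first paragraph of the proof of Lemma~\ref{greedy}, all chords from $T$ to the part of $X$ before the span have the same end there. No two of them start within distance two on $T$, as they would give routes whose lengths differ by one or two. The same holds after the span. So any three consecutive vertices of $T$ send at most two chords to $X$. If $k=3$, then all of $T$ sends at most two chords to $X$. Since $j\ge7$, it sends five to $Y$, contradicting $(*)$.

Let $k\ge4$. Call the ends in $Y$ of the chords at $t\in T$ the {\em feet} of $t$, and call $t$ {\em double} if it has at least two feet. Suppose that $t$ is double and that $t'$ is within distance two of $t$. They have no common foot $p$: otherwise we could go from $p$ to another foot of $t$ either directly through $t$ or by way of $t'$, and the lengths would differ by one or two. Also, no foot of $t'$ lies before or after all the feet of $t$, since this would give a tripod with centre $t$ and middle leg of length one. By symmetry, $t'$ cannot also be double.

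If $k\ge5$, a vertex that is not double sends at least two chords to $X$. So two of $t_1,t_2,t_3$ are double, a contradiction.

If $k=4$, then $j\ge5$. Among any three consecutive vertices of $T$, exactly one is double and the others have one foot each. Hence there are consecutive vertices $t,t',t''$, in one direction along $T$, with $t$ double. The feet $p'$ of $t'$ and $p''$ of $t''$ lie strictly between the two feet of $t$. If $p'=p''$, we have two routes whose lengths differ by one. Otherwise, $p'$ lies between $p''$ and a foot of $t$, which gives a tripod with middle leg $t'p'$. Both are contradictions.
\end{proof}

\medskip

\noindent{\bf Proof of Theorem~\ref{main}.}
Let $C$ be given by Lemma~\ref{untangle}. By (i), it is enough to show that $C$ is rich. So assume the second alternative of (iii), and discard the chords specified there.

By the pigeonhole principle, there is $B\in[n^{0.2},n^{0.3}]$ such that $O(\eta n)$ chords have width between $B/\log n$ and $B\log n$. Discard them. Partition $C$ into blocks of order $B$, the last possibly smaller, and discard the chords with an end within distance $B/\log n$ of the end of a block. Each remaining chord is either {\em inner}, with both ends in one block, or {\em long}, with width greater than $B\log n$. By (iii), long chords in different cells do not cross. In particular, there are $O(n/B)$ non-empty proper cells. From here on, only the remaining chords are considered.

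Call a block {\em flexible} if, with its inner chords, it has weight one. Call a proper cell {\em flexible} if either of the following holds.
\begin{enumerate}
\item[(1)] It contains three pairwise crossing chords.
\item[(2)] One of its blocks has an inner chord whose span has interior $T$, such that $T$, the other block and the chords between them form a gadget of weight one on that block.
\end{enumerate}
A flexible block or cell gives four ways to modify $C$, and the resulting changes in length form a set of weight one. In (2), we first use the inner chord as a shortcut. In (1), we either do nothing or switch on one of the three pairs. The changes are then $0$, $2-w$, $2-w'$ and $2-w-w'$ for some $w,w'$, and this set has weight one.

Take a maximal family of flexible blocks and cells in which no block is used twice. Modifications in different members can be combined freely. Indeed, a switch reverses one arc of the cycle, and every other member lies wholly inside or wholly outside that arc, so its crossing pairs still cross.

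Suppose that the family has at least $n^{0.6}$ members. Then there are arcs $X^*,Y^*$, equal or disjoint, each a union of blocks and of length $O(n/\log n)$, with the following property: at least $n^{0.55}$ members lie within $X^*$ if $X^*=Y^*$, or are cells between $X^*$ and $Y^*$ otherwise. By Lemma~\ref{collide}, the changes in length that they allow contain an $n^{0.51}$-progression. The rest of $C$ consists of one or two paths. If there are two, no chord joins them, since it would cross a chord of one of these cells; in that case join the paths end to end by a formal edge. Lemma~\ref{coarse}, applied to the resulting path, shows that $C$ is rich.

We may therefore assume that the family has fewer than $n^{0.6}$ members. Discard the $O(n^{0.9})$ chords meeting its blocks. Now no block or cell is flexible.

\medskip

Let $g=\lfloor2k/(k-2)\rfloor$, and call an inner chord {\em short} if its width is at most $g+1$. Suppose that there are at least $n^{0.6}$ short chords. Then some arc $X^*$, a union of blocks and of length $O(n/\log n)$, contains $n^{0.55}$ of them with disjoint spans. After translation, the lengths of the routes for $X^*$ contain a set $A$ as in Lemma~\ref{sweep}, with $D=n^{0.55}$. Discard the chords meeting $X^*$, and let $P$ be the rest of $C$. Let $a$ be the total order of the blocks of $P$ that meet a long chord, and let $b$ be the total order of its other blocks.

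By (ii), these other blocks contain at least $(k-2)b/2-O(\eta n)$ inner chords. Applying Lemma~\ref{greedy} in each of them, we obtain at least
\[
\frac{(k-2)b}{2(k-1)}-O(\eta n)
\]
routes for $P$ of different lengths. The shortest, $P^*$, still contains every block that meets a long chord. Apply Lemma~\ref{sweep} to $P^*$, with block size $B$ and with one long chord from each non-empty proper cell. This gives $a/g-O(n/\log n)$ further cycle lengths, smaller than those given by the previous routes together with $\min A$. Since $1/g\ge(k-2)/(2k)$, the total is at least $\frac{k-2}{2k}|C|-O(\eta n)$, and $C$ is rich.

We may therefore discard all short chords as well. Call a vertex of $C$ {\em deficient} if it has fewer than $k-2$ remaining chords. By (ii), there are $O(\eta n)$ deficient vertices.

\medskip

We finish by finding a large non-crossing family. By Lemma~\ref{greedy}, a proportion at least $1/(k-1)$ of the inner chords form a non-crossing family $\mathcal L$. Within a proper cell, crossing is the comparability relation of a partial order, and there is no chain of size three. So at least half of the long chords form a non-crossing family $\mathcal R$. We claim that only $O(\eta n)$ long chords cross a member of $\mathcal L$.

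Consider the interiors $I$ of the maximal spans in $\mathcal L$; these are disjoint. By $(*)$, and as no cell is flexible, fewer than $10k$ chords of any one proper cell end in a given $I$. So it suffices to show that there are $O(\eta n)$ pairs consisting of such an $I$ and a proper cell meeting it.

Within a block, no end of one proper cell lies strictly between two ends of another. Hence, in each of its blocks, a proper cell meets at most two sets $I$ that also meet another proper cell. This accounts for $O(n/B)$ pairs. Now suppose that $I$ meets exactly one proper cell. Choose an inner chord of least width whose span lies in the span containing $I$. It is not short, so if $I$ had no deficient vertex, Lemma~\ref{local} would make the block or the cell flexible. Thus $I$ contains a deficient vertex, and there are $O(\eta n)$ such sets $I$. This proves the claim.

After removing $O(\eta n)$ members, $\mathcal L\cup\mathcal R$ is non-crossing. It gives cycles of at least $m(C)/(k-1)-O(\eta n)$ different lengths on vertices of $C$. So $C$ is rich. \qed

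\bigskip

Verstra\"ete~\cite{V2} asked whether a linear bound holds for all Hamiltonian graphs of minimum degree at least three. We have not settled this. Our proof uses the upper bound on the degrees throughout, and in Lemma~\ref{greedy} the loss at each step grows with the maximum degree. It is natural to ask whether $n/6-o(n)$ is the answer in that generality too.

The extremal examples are bipartite, and so have even order. For even $k$ and odd $n$, we do not know whether the constant in Theorem~\ref{main} can be increased. We also do not know whether $\frac{k-2}{2k}n+k$ is the exact minimum when $n$ is a large multiple of $2k$.

\end{document}
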